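\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,hscale=0.72,vscale=0.77,centering]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\dd}{\mathsf d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{Tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Transition density and tails of the Landau equation]
{The Landau equation for hard, soft and Coulomb potentials:
transition density and exact tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove matching upper and lower bounds for the transition density of the
spatially homogeneous Landau equation with potential $|z|^\gamma$,
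$-3\le\gamma\le1$. They hold for all pairs of velocities and, unless
$\gamma=-1$, uniformly in time. For $\gamma>-1$, the density is Gaussian on a
cylinder, around a deterministic slowing-down curve. For $\gamma<-1$, which
includes Coulomb interactions, it splits into a travelling shell and a thermal
core. We then compute the tails of the solutions, with the exact constant in the
exponent. For hard potentials, every solution of finite energy has at each
positive time an isotropic Gaussian tail, whose temperature is the mean of the
two largest eigenvalues of the pressure tensor at that time.
\end{abstract}
\maketitle

\section{Statement of the problem and existing results}

The spatially homogeneous Landau equation governs the distribution $f(t,v)$ of
velocities $v\in\R^3$ in a gas where grazing collisions prevail. It reads
\begin{equation}\label{landau}
\partial_tf=\nabla\cdot\int_{\R^3}a(v-v_*)
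\bigl(f(t,v_*)\nabla f(t,v)-f(t,v)\nabla f(t,v_*)\bigr)dv_*,
\end{equation}
with $a(z)=|z|^\gamma(|z|^2\mathrm{Id}-z\otimes z)$ and $\gamma\in[-3,1]$. One
speaks of hard potentials, Maxwellian molecules or soft potentials according as
$\gamma$ is positive, zero or negative. The case of a plasma is the Coulomb
potential $\gamma=-3$. We normalize the conserved quantities by
\begin{equation}\label{norm}
\int f\,dv=1,\qquad\int vf\,dv=0,\qquad\int|v|^2f\,dv=3,
\end{equation}
so that the equilibrium is the standard Gaussian density $M$.

Let $\bar a=a*f$, $\bar b=-2(|z|^\gamma z)*f$ and $\bar c=-\nabla\cdot\bar b$.
Thus $\bar c=2(3+\gamma)|z|^\gamma*f$ if $\gamma>-3$, and $\bar c=8\pi f$ if
$\gamma=-3$. Once $f$ is known, it is one solution of the linear equation
\begin{equation}\label{lin}
\partial_tg=\nabla\cdot(\bar a\nabla g-\bar bg)=\bar a:\nabla^2g+\bar c\,g .
\end{equation}
The fundamental solution $f_x(t,v)$ of \eqref{lin} is the transition density of
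a tagged particle with initial velocity $x$ (see Gu\'erin \cite{Gu}). It tells
how fast particles are produced and how they are slowed down. The estimates of
Aronson \cite{Ar} do not apply to it: the eigenvalues of $\bar a$ are of order
$|v|^\gamma$ in the radial direction and $|v|^{\gamma+2}$ in the tangential ones,
and the drift is of order $|v|^{\gamma+1}$.

Several pointwise bounds are known for $f$ itself. Gaussian lower bounds go back
to Villani \cite{Vi} and to Desvillettes and Villani \cite{DV}. For hard
potentials, Snelson \cite{Sn} showed that Gaussian upper and lower bounds appear
instantaneously, and Fournier and Heydecker \cite{FH} obtained Gaussian moments
for measure data. For soft potentials, Gaussian upper bounds are propagated
\cite{CSS,GS}, and the optimal form of the lower bound is
$\exp(-C|v|^{2-\gamma})$, see \cite{HST}. None of these results identifies the
constant in the exponent. For Coulomb interactions, the filling of the tail has
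been described formally and numerically, see \cite{MRC,BGP}.

Less is known on the transition density. Gu\'erin, M\'el\'eard and Nualart
\cite{GMN} estimated it by Malliavin calculus, for kernels comparable to the
Maxwellian one. Delarue, Menozzi and Nualart \cite{DMN} found its multi-scale
structure for $\gamma=0$, by writing the tagged particle as the product of a
Brownian motion on the rotation group and of a conditionally Gaussian process.
They asked what happens for hard and soft potentials, where no such formula is
available.

We answer this question. Theorems \ref{thm1} and \ref{thm2} give explicit
two-sided bounds for $f_x(t,v)$, with the same prefactor on both sides and with
constants independent of $t$, $x$ and $v$. They show a transition at
$\gamma=-1$. Above this value, friction brings nearby speeds together, and the
particle stays within a bounded distance of a deterministic speed. Below it,
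friction pulls nearby speeds apart, and the fluctuations acquired at the
beginning are amplified.

These bounds lead to the exact tails, given in Theorem \ref{thm3}. For hard
potentials, the tail has no memory and no direction: it is Gaussian, with a
temperature read off the current pressure tensor. So it is hotter than the
equilibrium whenever the pressure is anisotropic. Yet it is never so hot as to
exclude $f(t)$ from the space $L^2(M^{-1})$ of the linearized theory. For soft
potentials, the tail keeps track of the whole history of the pressure.

Our approach is geometric. The tagged particle is a uniformly elliptic diffusion
on a cylinder, run with the clock $|v|^\gamma dt$ and carried by a radial flow.
The spherical factor of the cylinder takes the place of the rotations of
\cite{DMN}. We combine martingale estimates with the local theory of Moser
\cite{Mo} and of Aronson and Serrin \cite{AS}, applied in a frame that moves with
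the flow. The idea of centring a density estimate on a deterministic flow is
taken from Delarue and Menozzi \cite{DM}, and that of rescaling the Landau
operator at large velocities from Cameron, Silvestre and Snelson \cite{CSS}.

One regime is not covered. For $\gamma=-1$, where logarithmic corrections are to
be expected, our bounds are uniform only up to times of order $|x|\vee|v|$.

Section \ref{s2} contains the statements, and Section \ref{s3} the preliminary
estimates. The two density estimates are proved in Sections \ref{s4} and
\ref{s5}, and the tails are computed in Section \ref{s6}.

\section{Strategy and Main Results}\label{s2}

\subsection{The Landau process and its geometry}
Write $\jb v=(1+|v|^2)^{1/2}$. Unless stated otherwise, $f$ solves
\eqref{landau}, \eqref{norm} and satisfies:

\medskip\noindent
\textbf{(A)} \emph{The function $f$ and its coefficients are continuous on
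$[0,\infty)\times\R^3$ and smooth for $t>0$, and $f(t,v)\le A_0\jb v^{-7}$.}

\medskip\noindent
All the constants in the density estimates depend only on $\gamma$ and $A_0$. If
(A) holds only up to some time, so do the estimates.

\begin{rmk}
No smallness is involved. Let $f(0)$ be continuous and bounded by some Gaussian.
By Guillen and Silvestre \cite[Theorem 1.2]{GS}, the solution is global and
satisfies (A) on bounded time intervals. The bound is also uniform in time. For
$\gamma>0$, see \cite{DV,FH}. For $\gamma\le0$, all the moments stay bounded: see
\cite{Vi} for $\gamma=0$, and otherwise interpolate between their polynomial
growth and the decay of the relative entropy \cite{C2,CDH}, \cite[Appendix A]{Li}.
The Fisher information decreases \cite{GS}, and the a priori estimates recalled
in \cite[Section 2]{GS} then give a Gaussian upper bound for all times.
\end{rmk}

Let $(X_t)_{t\ge0}$ be the diffusion started from $x$ with generator
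$\G_t=\bar a:\nabla^2+2\bar b\cdot\nabla$. Its coefficients are continuous and
locally elliptic, and $\G_t\jb v\le C$ by \eqref{gen} below. So it is unique in
law and does not explode. Its density $f_x(t,\cdot)$ is a positive smooth
solution of \eqref{lin} for $t>0$. Moreover,
\begin{equation}\label{rep}
f(t,v)=\int f(0,x)f_x(t,v)\,dx .
\end{equation}
Indeed, the right-hand side is the minimal nonnegative solution of \eqref{lin}
with datum $f(0)$, and both sides have unit mass.

We describe a velocity by $\rho(v)=\jb v$ and $\omega(v)=v/\jb v$, and we set
\[
\dd(v,w)=|\rho(v)-\rho(w)|+|\omega(v)-\omega(w)|,\qquad\nu(dv)=\jb v^{-2}dv .
\]
For this distance, $\R^3$ is a half cylinder $\R_+\times\mathbb S^2$ closed by a
cap, and $\nu$ is comparable to its volume. The two terms of $\dd$ are the radial
and tangential costs of \cite{DMN}. The mean effect of friction is the flow
$\phi_t$ of the vector field
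\[
F(v)=-2\jb v^\gamma v .
\]
Throughout the paper,
\[
r_0=\jb x,\qquad r=\jb v,\qquad\bar r=r_0\vee r,\qquad R_t=\jb{\phi_t(x)} .
\]

\subsection{Estimates in the contracting case}
The first result covers all times when $\gamma>-1$, and the initial regime for
every $\gamma$.

\begin{thm}\label{thm1}
Let $\gamma\in[-3,1]$ and $\theta=1\wedge(t\bar r^\gamma)$. There exist
$\theta_0\in(0,1)$ and $C\ge1$ such that
\begin{equation}\label{main1}
\frac{1}{C\theta^{3/2}r^2}\exp\Bigl(-C\frac{\dd(v,\phi_tx)^2}{\theta}\Bigr)
\le f_x(t,v)\le
\frac{C}{\theta^{3/2}r^2}\exp\Bigl(-\frac{\dd(v,\phi_tx)^2}{C\theta}\Bigr)
\end{equation}
for all $t>0$ and $x,v\in\R^3$ if $\gamma>-1$, and for all those with
$\theta\le\theta_0$ if $\gamma\le-1$.
\end{thm}

For $\gamma>0$, one has $R_t\le2\vee Ct^{-1/\gamma}$ whatever $x$ is. So, for
$t\ge1$, the density lies between two fixed Gaussians, uniformly in the initial
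velocity. For $\gamma\le-1$, \eqref{main1} holds for all $x,v$ on any bounded time
interval, with $C$ depending on the interval (see Subsection \ref{setup}).

\begin{rmk}
For $\gamma=0$, the bound is centred at $\phi_tx=e^{-2t}x$ and the variance
saturates. In the June 2014 version of \cite{DMN}, the radial cost is centred at
$|x|$ and the variance grows like $t$. The reason for the difference is that the
resolvent process used there, with its stated It\^o drift, is a rotation
multiplied by $e^{-(N-1)t/2}$ in dimension $N$. This damping is needed for the
energy to be conserved.
\end{rmk}

\subsection{Estimates in the expanding case}
For $\gamma<-1$, the remaining range of parameters is described by a sum of two
terms.

\begin{thm}\label{thm2}
Let $\kappa=-\gamma\in(1,3]$. Set $\sigma=t^{1-1/\kappa}$,
$\Delta=(r_0^\kappa-r^\kappa)/(2\kappa)-t$ and, for $c>0$,
\[
\Gamma_c=\frac{r^{\kappa-3}}{\sigma}\exp\Bigl(-c\frac{\Delta^2}{\sigma^2}\Bigr)
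+\exp\Bigl(-c\Bigl[r^2+\frac{\Delta_+^2}{\sigma^2}\Bigr]\Bigr).
\]
There exists $C\ge1$ such that $C^{-1}\Gamma_C\le f_x(t,v)\le C\,\Gamma_{1/C}$
whenever $t\bar r^\gamma\ge\theta_0$.
\end{thm}

Up to lower order terms, $\Delta$ is the time that the flow needs to go from
$r_0$ to $r$, minus the time available. The first term of $\Gamma_c$ accounts for
particles that are still slowing down, and the second one for those that have
been thermalized. In the Coulomb case, the first term is a plateau of height
$t^{-2/3}$ on the shell $|r_0^3-r^3-6t|\lesssim t^{2/3}$. The thermal core builds
up at time $r_0^3/6$, within a window of order $r_0^2$.

By \eqref{rep}, the two theorems also bound the solution. For instance, let
$\gamma<0$, $\gamma\ne-1$, and let $f(0)$ have compact support. Then, uniformly in
$t\ge1$, $f(t,v)$ lies between two multiples of functions of the form
$\exp(-c[\,|v|^2+|v|^{2-\gamma}/t\,])$.

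\subsection{Exact tails}
Let $\mathbf P(t)=\int v\otimes v\,f(t,v)dv$ be the pressure tensor. For a unit
vector $e$, set
\[
\lambda(t,e)=3-e\cdot\mathbf P(t)e,\qquad\Lambda(t)=\max_{|e|=1}\lambda(t,e).
\]
Thus $\Lambda(t)$ is the sum of the two largest eigenvalues of $\mathbf P(t)$.

\begin{thm}\label{thm3}
\emph{(i)} Let $\gamma\in(0,1]$. Let $f$ be any weak solution of \eqref{landau}
satisfying \eqref{norm}, the initial datum being an arbitrary probability measure
with these moments. Then, for every $t>0$,
\[
\lim_{|v|\to\infty}\frac{\log f(t,v)}{|v|^2}=-\frac1{\Lambda(t)} .
\]
\emph{(ii)} Let $\gamma\in[-3,0)$ and assume \emph{(A)}. Let $g=f_x$, or $g=f$ if
$f(0)$ has compact support. Then, for every $t>0$,
\[
\lim_{|v|\to\infty}\frac{\log g(t,v)}{|v|^{2-\gamma}}
=-\Bigl((2-\gamma)^2\int_0^t\Lambda(s)\,ds\Bigr)^{-1}.
\]
\end{thm}

The explanation is as follows. The radial diffusivity at $v$ is about
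$|v|^\gamma\lambda(t,v/|v|)$. Turning around the cylinder is much cheaper than
climbing along it. So a particle that reaches a large speed climbs in the
direction that maximizes $\lambda$, and turns at the end. For hard potentials,
the climb takes a vanishing time, so only the current pressure matters.

\begin{cor}\label{cor}
In case \emph{(i)}, for every $t>0$ and $1\le p\le3$, one has
$\int(f(t)/M)^pM\,dv<\infty$. However, $f(t,v)/M(v)\to\infty$ as $|v|\to\infty$ at
every time $t>0$ at which $\mathbf P(t)\ne\mathrm{Id}$.
\end{cor}

\begin{proof}
As $f(t)$ has a density, $\mathbf P(t)$ is positive definite and $\Lambda(t)<3$.
Hence $p/\Lambda(t)>(p-1)/2$ for $p\le3$. If $\mathbf P(t)\ne\mathrm{Id}$, then
$\Lambda(t)>2$.
\end{proof}

The case $p=2$ says that every solution enters at once the Hilbert space of the
linearized equation. The proof of exponential relaxation in \cite{C1} goes
through an enlargement of that space.

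\section{The Landau process: preliminary properties}\label{s3}

We denote by $c,C$ positive constants depending only on $\gamma$ and $A_0$, and
write $a\asymp b$ if $cb\le a\le Cb$. Also, $\hat v=v/|v|$.

\subsection{The coefficients and the flow}

\begin{lemma}\label{coef}
The coefficients are bounded for $|v|\le1$. For all $v,\xi\in\R^3$,
\begin{equation}\label{ell}
\xi\cdot\bar a\xi\asymp r^\gamma\bigl(|\xi|^2+|\xi\times v|^2\bigr).
\end{equation}
For $|v|\ge1$,
\begin{gather}
\bar a=a(v)+O(r^\gamma),\qquad\bar b=F(v)+O(r^{\gamma-1}),\qquad
\bar c=2(3+\gamma)r^\gamma+O(r^{\gamma-2}),\label{exp1}\\
\hat v\cdot\bar a\hat v=|v|^\gamma\bigl(\lambda(t,\hat v)+O(1/r)\bigr).\label{exp2}
\end{gather}
\end{lemma}

\begin{proof}
Each coefficient is the convolution of $f$ with a kernel homogeneous of degree
$j\in(-3,3]$, except $\bar c=8\pi f$ for $\gamma=-3$, which is bounded directly by
(A). The region $|v_*|\ge|v|/2$ contributes $O(r^{j-4})$. In the other region, we
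expand the kernel at $v$ to second order. The first order term is negligible
because $f$ is centred. This gives \eqref{exp1} and the upper bound in
\eqref{ell}. We get \eqref{exp2} in the same way from
$\hat v\cdot a(v-v_*)\hat v=|v-v_*|^\gamma|\hat v\times v_*|^2$.

For the lower bound, note that the ball $\{|v_*|\le3\}$ has mass at least $2/3$.
As $f\le A_0$, for some small $\varepsilon$ a mass $1/3$ lies in this ball and
outside the tube $\{|\xi\times(v-v_*)|\le\varepsilon|\xi|\}$. There,
$|v-v_*|\asymp r$ and $|\xi\times(v-v_*)|\ge c(|\xi|+|\xi\times v|)$.
\end{proof}

Let $B(y)=2(y^{\gamma+1}-y^{\gamma-1})$. Lemma \ref{coef} yields, on $\R^3$,
\begin{equation}\label{gen}
\begin{gathered}
\bar a:\nabla^2\rho=2\rho^{\gamma+1}+O(\rho^{\gamma-1}),\qquad
\G_t\rho=-B(\rho)+O(\rho^{\gamma-1}),\\
|\G_t\omega|+\nabla\rho\cdot\bar a\nabla\rho
+\textstyle\sum_i\nabla\omega_i\cdot\bar a\nabla\omega_i\le C\rho^\gamma .
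\end{gathered}
\end{equation}
Along the flow, $\dot\rho=-B(\rho)$ and $\dot\omega=-2\rho^{\gamma-2}\omega$. This
system has Lipschitz constant $O(m^\gamma)$ where $\rho\asymp m$. Hence there is
$\theta_1>0$ with the following property.

\medskip\noindent
\textbf{(F)} \emph{If $m\ge1$ and $|t|m^\gamma\le\theta_1$, then $\phi_t$ is defined
and $2$-Lipschitz for $\dd$ on the shell $\{m/100\le\rho\le100m\}$. It multiplies
$\rho$ there by a factor $1+O(|t|m^\gamma)\in[1/2,2]$.}

\medskip\noindent
We measure speeds with the clock $h(y)=\int_1^y(2z^{1+\gamma})^{-1}dz$, for which
\begin{equation}\label{clock}
h(R_t)=h(r_0)-t+\int_0^tR_s^{-2}ds .
\end{equation}
A $\dd$-ball of radius $\ell\le1$ has $\nu$-measure $\asymp\ell^3$. A shell
$\{y\le\rho\le y+1\}$, $y\ge1$, has $\nu$-measure $\asymp1$. Two points $v,w$ are
joined by a radial segment and an arc of a great circle, of total length at most
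$C\dd(v,w)$, along which $\rho$ stays between $\rho(v)$ and $\rho(w)$.

\subsection{Harnack inequalities along the flow}
In this subsection, $g$ is a positive solution of \eqref{lin} for $t>0$, and
$q=\rho^2g$ is the corresponding density with respect to $\nu$.

\begin{lemma}\label{local}
There is $c_0\in(0,1)$ such that, if $0<\tau\le c_0(t\wedge r^{-\gamma})$ and
$\ell=(\tau r^\gamma)^{1/2}$, then
\begin{gather}
q(t,v)\le C\ell^{-3}\sup_{t-\tau\le s\le t}
\int_{\dd(w,\phi_{s-t}v)\le\ell}g(s,w)\,dw,\label{mean}\\
q(t-\tau,w)\le Cq(t,v)\qquad\text{if }\ \dd(w,\phi_{-\tau}v)\le\ell.\label{harn}
\end{gather}
\end{lemma}

\begin{proof}
We use the two local estimates of \cite{Mo,AS} for nonnegative solutions of
$\partial_s\tilde g=\operatorname{div}(\mathsf A\nabla\tilde g-\mathsf b\tilde g)$,
where $\mathsf A$ is measurable, bounded and uniformly elliptic and $\mathsf b$ is
bounded. On a parabolic cylinder of radius at most $1$, the value at the centre
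of the top is at most $C$ times the mean over the cylinder. It is also at least
$c$ times the values on an earlier interior slice.

If $r$ is bounded, these apply to \eqref{lin} directly. Otherwise, we use the
coordinates $z=|w|-|\phi_{s-t}v|\in[-1,1]$ and $\hat w\in\mathbb S^2$. The density
$\tilde g=|w|^2g$ solves an equation of the above form on
$[-1,1]\times\mathbb S^2$. By \eqref{ell} and (F),
$\mathsf A\asymp r^\gamma\mathrm{Id}$. The field $\mathsf b$ is the sum of
$2\mathsf A\nabla\log|w|$ and of $\bar b$, written in these coordinates, minus the
velocity of the frame. By \eqref{exp1}, the terms of order $r^{\gamma+1}$ cancel
and $|\mathsf b|\le Cr^\gamma$. It remains to multiply time by $r^\gamma$ and to
work in a chart of the sphere.
\end{proof}

\begin{lemma}\label{chain}
Let $0<s<t$, $m=\rho(w)\vee\rho(v)$ and $\vartheta=(t-s)m^\gamma$. Then
\begin{equation}\label{H1}
\log\frac{q(s,w)}{q(t,v)}\le C\Bigl[m^2\Bigl(\vartheta+\frac1\vartheta\Bigr)
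+\log\frac ts\Bigr].
\end{equation}
If moreover $\rho(w)\wedge\rho(v)\ge m/20$ and $\vartheta\le\theta_1$, then
\begin{equation}\label{H2}
\log\frac{q(s,w)}{q(t,v)}\le C\Bigl[1+\frac{\dd(v,\phi_{t-s}w)^2}{\vartheta}
+\log\frac ts\Bigr].
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be a Lipschitz path from $w$ to $v$ on $[s,t]$. Let $e$ be the length of
$\dot\xi-F(\xi)$ in the infinitesimal metric of $\dd$, and set
\[
J=\int_s^t\bigl(\rho(\xi)^{-\gamma}e^2+\rho(\xi)^\gamma+1/s'\bigr)ds' .
\]
We claim that the left-hand sides above are at most $C(1+J)$. Cut $[s,t]$ into at
most $1+J/\varepsilon$ intervals, each contributing at most $\varepsilon$ to $J$.
Let $[s_1,s_2]$ be one of them, $\tau=s_2-s_1$ and $y=\rho(\xi_{s_2})$. On it,
$\int e\le\varepsilon$ and $|\frac{d}{ds'}\log\rho(\xi)|\le2\rho(\xi)^\gamma+e$.
So $\rho(\xi)\asymp y$ and $\tau\le C\varepsilon(s_2\wedge y^{-\gamma})$. The
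Gronwall and Cauchy--Schwarz inequalities give
\[
\dd(\xi_{s_1},\phi_{-\tau}\xi_{s_2})\le C\int_{s_1}^{s_2}e
\le C(\varepsilon\tau y^\gamma)^{1/2}.
\]
For $\varepsilon$ small, \eqref{harn} applies on each interval, which proves the
claim.

For \eqref{H1}, go radially from $w$ to $0$ and then to $v$, with
$\rho(\xi)^{-\gamma/2}|\dot\xi|$ constant. This constant is at most
$Cm^{1-\gamma/2}/(t-s)$, and is of that order if $m\ge2$. Hence
\[
\int\rho(\xi)^{-\gamma}|\dot\xi|^2\le\frac{Cm^2}\vartheta,\qquad
\int\rho(\xi)^{2+\gamma}\le\frac{C(t-s)}{m^{1-\gamma/2}}
\int_0^m\jb y^{2+\gamma/2}dy\le Cm^2\vartheta,
\]
the second bound being obvious if $m\le2$. As $e\le C|\dot\xi|+C\rho(\xi)^{1+\gamma}$,
these two integrals and $\log(t/s)$ control $J$.

For \eqref{H2}, take $\xi_{s'}=\phi_{s'-t}(\eta_{s'})$, where $\eta$ joins
$\phi_{t-s}w$ to $v$ at constant speed along the path described after
\eqref{clock}. By (F), $\rho(\xi)\asymp m$ and
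$e\le C\dd(v,\phi_{t-s}w)/(t-s)$.
\end{proof}

\subsection{Deviations from the flow}
We write $[N]$ for the bracket of a continuous local martingale $N$ started at
$0$. Bernstein's inequality states that
$\P(\sup_{s\le t}|N_s|\ge u,\ [N]_t\le V)\le2\exp(-u^2/2V)$.

\begin{lemma}\label{exit}
There is $\theta_2>0$ such that
\begin{align}
\P\Bigl(\sup_{s\le t}\dd(X_s,\phi_sx)\ge u\Bigr)
&\le C\exp\Bigl(-\frac{cu^2}{tr_0^\gamma}\Bigr)
&&\text{if }tr_0^\gamma\le\theta_2,\ \ 0<u\le r_0/4,\label{E1}\\
\P\Bigl(\sup_{s\le t}\rho(X_s)\ge m/2\Bigr)
&\le C\exp\Bigl(-\frac{cm^2}{tm^\gamma}\Bigr)
&&\text{if }tm^\gamma\le\theta_2,\ \ m\ge4r_0.\label{E2}
\end{align}
\end{lemma}

\begin{proof}
Let $\vartheta=tr_0^\gamma$. Until the distance reaches $u$, both points satisfy
$\rho\asymp r_0$. By \eqref{gen}, the difference of their coordinates
$(\rho,\omega)$ is then the sum of a martingale with bracket at most $C\vartheta$
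and of a term bounded by $C\vartheta(1+u)$. We may assume $u\ge\sqrt\vartheta$, so
that this term is at most $u/2$ if $\theta_2$ is small. Bernstein's inequality
gives \eqref{E1}.

Let $\psi$ be smooth and nondecreasing, equal to $0$ on $[0,1/4]$ and to $1$ on
$[1/2,\infty)$. As $B\ge0$, the process $m\psi(\rho(X_s)/m)$ has drift at most
$Cm^{\gamma-1}$. Its bracket grows at rate at most $Cm^\gamma$. This gives
\eqref{E2}.
\end{proof}

The next lemma controls the delay accumulated over many scales. It will be used
for $X$ and for a time-reversed process.

\begin{lemma}\label{lag}
Let $\varsigma=\pm1$ and $C_0>0$. Let $\rho_s$ be a continuous semimartingale with
\[
d\rho_s=(2\varsigma\rho_s^{1+\gamma}+e_s)ds+dN_s,\qquad
|e_s|\le C_0\rho_s^{\gamma-1},\qquad d[N]_s\le C_0\rho_s^\gamma ds .
\]
Set $G_s=h(\rho_s)-h(\rho_0)-\varsigma s$. There are $K,c_*,C$, depending on
$\gamma$ and $C_0$, with the following property. Let $K\le r_-<r_+\le\infty$, and
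let $\zeta$ be a bounded stopping time up to which $\rho_s\in[r_-,r_+]$. If
$|\mu|\le c_*y^{2+\gamma}$ for all $y\in(r_-,r_+)$, then
\[
\E\exp\Bigl(\mu G_\zeta+C_0\int_0^\zeta\rho_s^{\gamma-2}ds\Bigr)
\le C\exp\Bigl(C\mu^2\int_{r_-}^{r_+}y^{-3-2\gamma}dy\Bigr).
\]
\end{lemma}

\begin{proof}
For $A>0$, let $\Theta(y)=A\int_{r_-}^y(\mu^2z^{-3-2\gamma}+z^{-3})dz$ and
\[
Z_s=\mu G_s-\varsigma\Theta(\rho_s)+C_0\int_0^s\rho_{s'}^{\gamma-2}ds' .
\]
Set $k=\mu^2\rho^{-2-\gamma}+\rho^{\gamma-2}$, so that $\rho^{1+\gamma}\Theta'=Ak$
and $|\mu|\rho^{-2}\le k$. We have $dG=O(\rho^{-2})ds+h'(\rho)dN$ and
$|\Theta''|\le C\Theta'/\rho$. By It\^o's formula, the drift of $e^Z$ is at most
$e^Z$ times
\[
Ck+Ak\bigl(-2+C\rho^{-2}+C\Theta'/\rho\bigr),
\qquad\text{with}\quad\Theta'/\rho\le A(c_*^2+K^{-4}).
\]
This is negative if we choose $A$ large, and then $K$ large and $c_*$ small. So
$e^Z$ is a supermartingale up to $\zeta$. We conclude with
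$0\le\Theta\le A+A\mu^2\int_{r_-}^{r_+}y^{-3-2\gamma}dy$.
\end{proof}

\section{Proof of the Density Estimates in the Contracting case}\label{s4}

In this section and the next, $q=\rho^2f_x$. We fix $\theta_0\le1/500$, small
compared with $\theta_1$ and $\theta_2$.

\subsection{Short time regime}\label{short}
Here $\gamma\in[-3,1]$ is arbitrary and $\theta=t\bar r^\gamma\le\theta_0$. We set
$\delta=\dd(v,\phi_tx)$.

\medskip
\textit{Upper bound.} We apply \eqref{mean} with
$\tau=c_0t\min(1,(r/\bar r)^{-\gamma})$. Then
$c_0\theta r/\bar r\le\ell^2\le\theta$. By (F), $\bar r/r\le C(1+\delta)$. A power
of $1+\delta$ is absorbed by the exponential, so it is enough to prove that
\begin{equation}\label{goal}
\P\bigl(\dd(X_s,\phi_{s-t}v)\le\ell\bigr)\le Ce^{-c\delta^2/\theta},
\qquad t-\tau\le s\le t .
\end{equation}
If $r\ge4r_0$, this event implies $\rho(X_s)\ge r/2$, while $\delta\le2r$. So
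\eqref{goal} follows from \eqref{E2}.

If $r\le4r_0$, then $tr_0^\gamma\asymp\theta$ and $\delta\le6r_0$. By (F),
\[
\dd(\phi_{s-t}v,\phi_sx)\ge\min(r_0/4,\delta/2)\ge\delta/24 .
\]
We may assume $\delta\ge48\ell$. Then \eqref{goal} follows from \eqref{E1} with
$u=\delta/48$.

\medskip
\textit{Lower bound.} Let $s_1=\min(t/2,\theta_0r_0^{-\gamma})$ and
$\theta_*=s_1r_0^\gamma$. By \eqref{E1}, $X_{s_1}$ lies within a distance
$C\sqrt{\theta_*}\le1/4$ of $\phi_{s_1}x$ with probability at least $1/2$. So there
is a point $w$ such that
\begin{equation}\label{seed}
\dd(w,\phi_{s_1}x)\le C\sqrt{\theta_*},\qquad q(s_1,w)\ge c\,\theta_*^{-3/2}.
\end{equation}
If $r_0/4\le r\le4r_0$, then $s_1\asymp t$ and $\theta_*\asymp\theta$. By (F),
$\dd(v,\phi_{t-s_1}w)\le\delta+C\sqrt\theta$, and \eqref{H2} gives the result.

Otherwise $\delta\ge\bar r/4$. We apply \eqref{H1}, where $m\asymp\bar r$,
$\vartheta\asymp\theta$ and $t/s_1\le2\bar r^3$. It gives
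$q(t,v)\ge c\exp(-C\bar r^2/\theta)$. This is the result, because
$\theta^{-3/2}\le C\exp(\bar r^2/\theta)$.

\subsection{Long time regime}
We now assume $\gamma>-1$. Then $B'(y)\ge2(1+\gamma)y^\gamma$, so the flow
decreases the radial distances.

\begin{lemma}\label{conc}
For all $t,u\ge0$, $\ \P(|\rho(X_t)-R_t|\ge u)\le Ce^{-cu^2}$.
\end{lemma}

\begin{proof}
\textit{Upper deviation.} Let $z=(\rho-R_s)_+$ and $\Phi=\exp(\varepsilon z^2)$.
Where $z>0$, we have $B(\rho)-B(R_s)\ge c\rho^\gamma z$. By \eqref{gen}, for
$\varepsilon$ small,
\[
(\partial_s+\G_s)\Phi\le\varepsilon\rho^\gamma(C-cz^2)\Phi\,\mathbf1_{z>0}
\le R_s^\gamma(C-c\Phi).
\]
For the last inequality, note that $\rho\asymp R_s$ if $z$ is positive and
bounded, and that $\rho^\gamma z^2\ge cR_s^\gamma$ if $z\ge1$. By localization and
Fatou's lemma, $\E\Phi(t,X_t)\le C$.

\textit{Lower deviation.} It is enough to consider $K'\le u\le R_t/2$, with $K'$ a
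large constant. Let $r_-=R_t-u$, and let $\zeta$ be the minimum of $t$ and of the
hitting time of $r_-$ by $\rho(X)$. By \eqref{clock}, on the event
$\{\rho(X_t)\le r_-\}$,
\[
G_\zeta\le h(r_-)-h(R_t)+CR_t^{-2-\gamma}\le-cuR_t^{-1-\gamma}.
\]
We apply Lemma \ref{lag} with $\varsigma=-1$, $r_+=\infty$ and
$\mu=-\varepsilon uR_t^{1+\gamma}$. The integral there is at most
$CR_t^{-2-2\gamma}$. The probability is thus at most
$C\exp(-c\varepsilon u^2+C\varepsilon^2u^2)$, and we choose $\varepsilon$ small.
\end{proof}

Let $t\bar r^\gamma\ge\theta_0$ and $m=r\vee R_t$. Then $tm^\gamma\ge c$. This is
clear for $\gamma\le0$, and follows from $R_t^{-\gamma}\le r_0^{-\gamma}+2\gamma t$
for $\gamma>0$. As $\theta\asymp1$ and the tangential cost is at most $2$, we have
to show that
\[
c\,e^{-C(r-R_t)^2}\le q(t,v)\le Ce^{-c(r-R_t)^2}.
\]

\textit{Upper bound.} We apply \eqref{mean} with $\tau=c_0(t\wedge r^{-\gamma})$.
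Then $\ell\le1$ and $\ell^{-2}\le Cm/r\le C(1+|r-R_t|)$. By contraction,
$|\rho(\phi_{s-t}v)-R_s|\ge|r-R_t|$ for $t-\tau\le s\le t$. Lemma \ref{conc}
concludes.

\medskip
\textit{Lower bound.} Let $s=t-\varepsilon m^{-\gamma}$, with $\varepsilon$ so
small that $s\ge t/2$ and $R_s\le2m$. By Lemma \ref{conc}, there are a constant
$K_0$ and a point $w$ with $|\rho(w)-R_s|\le K_0$ and $q(s,w)\ge c$. If
$r\wedge R_t\ge m/2$ and $m\ge4K_0$, we apply \eqref{H2}, noting that
$\dd(v,\phi_{t-s}w)\le|r-R_t|+K_0+2$. Otherwise $m\le2|r-R_t|+4K_0$. As
$\rho(w)\vee r\asymp m$, \eqref{H1} gives $q(t,v)\ge ce^{-Cm^2}$. Theorem
\ref{thm1} is proved.\qed

\section{The expanding case}\label{s5}

The radial spread of $X_t$ is now large, and \eqref{mean} no longer gives the
right prefactor. We let the noise act during a first stage, to which Theorem
\ref{thm1} applies. We then carry the density from this stage to the point
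$(t,v)$ by means of a time-reversed diffusion.

\subsection{Set-up}\label{setup}
Let $t\bar r^\gamma\ge\theta_0$ and $L=t^{1/\kappa}$. Thus $t=L\sigma$,
$\bar r\le CL$, $\Delta=h(r_0)-h(r)-t$ and $|\Delta|\le CL\sigma$.

If $L$ is bounded, then $t$, $1/t$, $r_0$ and $r$ are bounded. In that case
$q(t,v)\asymp1$, by \eqref{mean}, \eqref{seed} and \eqref{H1}. (This holds for
any $\gamma<0$, and extends \eqref{main1} to bounded time intervals.) So we
assume that $L$ is large. We set
\[
t_1=\theta_0(L/8)^\kappa\le t/8,\qquad r_+=C_1L,
\]
with $C_1$ so large that $r_+\ge4\bar r$, $tr_+^\gamma\le\theta_0$ and
$h(r_+)\ge h(r)+2t$. By \eqref{mean},
\begin{equation}\label{crude}
q(s,w)\le C\qquad\text{for }s\ge t_1,\ \ \rho(w)\le r_+ .
\end{equation}
We say that the particle is \emph{fast} if $r_0\ge L/8$, and \emph{slow}
otherwise. For a slow particle, $h(r_0)\le t/16$ and $\Delta\le-t/2$. For a fast
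one, $R_{t_1}\asymp L$, and \eqref{clock} and Theorem \ref{thm1} give
\begin{equation}\label{stage}
\begin{gathered}
h(R_{t_1})=h(r_0)-t_1+O(\sigma),\\
c\,e^{-C(\rho(w)-R_{t_1})^2}\le q(t_1,w)\le Ce^{-c(\rho(w)-R_{t_1})^2}
\qquad\text{for }\rho(w)\le r_+ .
\end{gathered}
\end{equation}
Note also that $h'(y)\le C\sigma$ for $y\le2r_+$, and that $h'(y)\asymp\sigma$ for
$y\asymp L$.

\subsection{The reversed process}
Let $U=\rho^{3+\gamma}f_x=\rho^{1-\kappa}q$. By \eqref{lin},
\[
\partial_sU=\widehat\G_sU+WU,\qquad
\widehat\G_s=\bar a:\nabla^2-2(3+\gamma)\rho^{-1}\bar a\nabla\rho\cdot\nabla,
\]
with $W=\bar c+\rho^{3+\gamma}\,\bar a:\nabla^2\rho^{-3-\gamma}$. The weight is
chosen so that the leading terms of $W$ cancel. Indeed, \eqref{exp1} and
\eqref{gen} give
\[
|W|\le C\rho^{\gamma-2},\qquad
\widehat\G_s\rho=2\rho^{1+\gamma}+O(\rho^{\gamma-1}).
\]
Assume that $r\ge K_1$, a large constant. Let $Y$ be the diffusion started from
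$v$ with generator $\widehat\G_{t-s}$ at time $s$. Let $\zeta$ be the minimum of
$t-t_1$ and of the exit time of $\rho(Y)$ from $(r/2,r_+)$. By It\^o's formula,
\begin{equation}\label{FK}
U(t,v)=\E\Bigl[\exp\Bigl(\int_0^\zeta W(t-s,Y_s)ds\Bigr)U(t-\zeta,Y_\zeta)\Bigr].
\end{equation}
Set $\mathcal W=\exp\int_0^\zeta|W(t-s,Y_s)|ds$ and
$G=h(\rho(Y_\zeta))-h(r)-\zeta$. We claim that, for $u\ge0$,
\begin{equation}\label{back}
\E\bigl[\mathcal W;\ \rho(Y_\zeta)=r/2\bigr]\le e^{-cr^2},\qquad
\E\bigl[\mathcal W;\ |G|\ge u\sigma\bigr]\le Ce^{-c(u\wedge r)^2}.
\end{equation}
The first bound holds because $(\widehat\G_s+|W|)e^{-\varepsilon\rho^2}\le0$ for
$\varepsilon$ small and $\rho\ge K_1/2$. The second one is Lemma \ref{lag} with
$\varsigma=1$, $r_-=r/2$ and $\mu=\pm\varepsilon(u\wedge r)/\sigma$. This choice is
admissible, since $r/\sigma\le C\min(r^{2-\kappa},L^{2-\kappa})$. The integral in
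that lemma is at most $C\sigma^2$, because $\kappa>1$. Finally, for a fast
particle, \eqref{stage} gives
\begin{equation}\label{link}
h(\rho(Y_\zeta))-h(R_{t_1})=G-\Delta+O(\sigma)\qquad\text{on }\{\zeta=t-t_1\}.
\end{equation}

\subsection{Proof of the Upper Bound in Theorem \ref{thm2}}

\subsubsection{First Step}
We prove that
\begin{equation}\label{UA}
q(t,v)\le C\frac{r^{\kappa-1}}\sigma e^{-c\Delta^2/\sigma^2}+Ce^{-cr^2}.
\end{equation}
For $r\le K_1$, this is \eqref{crude}. Otherwise we use \eqref{FK}. An exit at
$r/2$ contributes at most $Ce^{-cr^2}$, by \eqref{crude} and \eqref{back}. On the
sphere $\{\rho=r_+\}$, Theorem \ref{thm1} gives $U\le Ce^{-cL^2}$ at all times in
$[t_1,t]$. So an exit there also contributes at most $Ce^{-cr^2}$. It remains to
treat the event $\{\zeta=t-t_1\}$.

Let the particle be fast. By \eqref{stage} and \eqref{link}, on this event,
\[
U(t_1,Y_\zeta)\le\frac C\sigma\exp\Bigl(-c\frac{(G-\Delta)^2}{\sigma^2}\Bigr).
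\]
Here we have used
$\rho(Y_\zeta)^{1-\kappa}\le C\sigma^{-1}(1+|\rho(Y_\zeta)-R_{t_1}|)^{\kappa-1}$.
We split according to whether $|G|\le|\Delta|/2$ or not, and use \eqref{back}. The
contribution is at most $C\sigma^{-1}(e^{-c\Delta^2/\sigma^2}+e^{-cr^2})$.

Let the particle be slow. If $|G|\le t/4$, then $h(\rho(Y_\zeta))\ge t/2$, so
$\rho(Y_\zeta)\ge L\ge8r_0$. Theorem \ref{thm1} then gives
$U(t_1,Y_\zeta)\le Ce^{-cL^2}$. The event $\{|G|\ge t/4\}$ contributes at most
$Ce^{-cr^2}$, by \eqref{crude} and by \eqref{back} with $u=L/4$.

Multiplying by $r^{\kappa-1}$, we obtain \eqref{UA}.

\subsubsection{Second Step}
We prove that
\begin{equation}\label{UB}
q(t,v)\le Ce^{-c\Delta_+^2/\sigma^2}.
\end{equation}
By \eqref{crude}, we may assume $\Delta\ge K'\sigma$, with $K'$ large. We apply
\eqref{mean} with $\tau=c_0\theta_0r^\kappa$, so that $\ell\asymp1$. Fix
$s\in[t-\tau,t]$, and let $G_{s'}=h(\rho(X_{s'}))-h(r_0)+s'$. If
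$\dd(X_s,\phi_{s-t}v)\le\ell$, then \eqref{clock} gives
$h(\rho(X_s))\le h(r)+t-s+C\sigma$. Hence $G_s\le-\Delta/2$.

Define $r_-$ by $h(r_-)=\Delta/4$. Then $r_-<r_0$, because
$h(r_0)\ge\Delta+t$. Let $\zeta'$ be the minimum of $s$ and of the exit time of
$\rho(X)$ from $(r_-,r_+)$. If the exit occurs at $r_-$, then
$G_{\zeta'}\le\Delta/4-h(r_0)+t\le-\Delta/2$. By \eqref{E2}, an exit at $r_+$ has
probability at most $Ce^{-cL^2}\le Ce^{-c'\Delta^2/\sigma^2}$. So it is enough to
bound $\P(G_{\zeta'}\le-\Delta/2)$.

We apply Lemma \ref{lag} with $\varsigma=-1$ and $\mu=-\varepsilon\Delta/\sigma^2$.
This is admissible: as $\Delta\asymp r_-^\kappa$ and $r_-\le CL$, we have
$\Delta/\sigma^2\le C\min(r_-^{2-\kappa},L^{2-\kappa})$. This proves \eqref{UB}.

\subsubsection{Final Step}
By \eqref{UB}, the last term of \eqref{UA} can be replaced by the minimum of
$Ce^{-cr^2}$ and $Ce^{-c\Delta_+^2/\sigma^2}$. We bound this minimum by the
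geometric mean, and get $f_x(t,v)\le C\Gamma_c$.

\subsection{Proof of the Lower Bound in Theorem \ref{thm2}}
We bound $f_x$ from below by each of the two terms of $\Gamma_C$.

\subsubsection{First Step}
There are constants $u_0$ and $K_2$ such that, for $t\ge1$,
\begin{equation}\label{tight}
t\ge h(r_0)+u_0\sigma\quad\Longrightarrow\quad\P\bigl(\rho(X_t)\le K_2\bigr)\ge1/2 .
\end{equation}
To see this, we integrate the upper bounds over $\{r\ge K_2\}$, noting that
$r_0^\kappa\le7t$. Where $r^\kappa\ge t/\theta_0$, we have $r\ge4r_0$, and Theorem
\ref{thm1} gives $q\le Ce^{-cr^2}$. Elsewhere we use \eqref{UA}. With the variable
$u=-\Delta/\sigma\ge u_0$, the integral of its first term is at most
$C\int_{u_0}^\infty e^{-cu^2}du$. This proves \eqref{tight}. As (A) is invariant
under time shifts, \eqref{tight} also holds for the process started at a later
time.

\subsubsection{Second Step}
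Let $s=t-\theta_0r^\kappa/2\ge t/2$. We claim that
\begin{equation}\label{core}
\P\bigl(\rho(X_s)\le K_2\bigr)\ge
c\exp\Bigl(-C\frac{(h(r_0)-s)_+^2}{\sigma^2}\Bigr).
\end{equation}
For a slow particle, this follows from \eqref{tight}, since $L$ is large. For a
fast one, define $y$ by $h(y)=s-t_1-u_0\sigma$, so that $y\asymp L$. We integrate
\eqref{stage} over the shell of unit thickness just below $y\wedge R_{t_1}$. This
gives
\[
\P\bigl(\rho(X_{t_1})\le y\bigr)\ge c\,e^{-C(R_{t_1}-y)_+^2},
\qquad(R_{t_1}-y)_+\le C+C\frac{(h(r_0)-s)_+}{\sigma}.
\]
The Markov property at time $t_1$ and \eqref{tight} yield \eqref{core}.

Now $(h(r_0)-s)_+\le\Delta_++Cr^\kappa\le\Delta_++Cr\sigma$. By \eqref{core}, there
is a point $w$ with $\rho(w)\le K_2$ and
$q(s,w)\ge c\exp(-C[r^2+\Delta_+^2/\sigma^2])$. We apply \eqref{H1} from $(s,w)$ to
$(t,v)$, with $m\asymp r$ and $\vartheta\asymp1$, and obtain
\begin{equation}\label{LB}
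q(t,v)\ge c\exp\bigl(-C[r^2+\Delta_+^2/\sigma^2]\bigr).
\end{equation}

\subsubsection{Final Step}
It remains to prove that
\begin{equation}\label{LA}
q(t,v)\ge c\,\frac{r^{\kappa-1}}{\sigma}e^{-C\Delta^2/\sigma^2}.
\end{equation}
As $r^{\kappa-1}\le C\sigma$, this follows from \eqref{LB} if $r$ is bounded. It
also does if the particle is slow, for then $r\le C|\Delta|/\sigma$.

So let the particle be fast and $r$ be large. By \eqref{back}, there is a constant
$u_1$ such that, with probability at least $1/2$,
\[
\rho(Y_\zeta)>r/2,\qquad|G|\le u_1\sigma,\qquad\mathcal W\le C .
\]
An exit at $r_+$ would give $G\ge t>u_1\sigma$. So $\zeta=t-t_1$ on this event.
Moreover $h(\rho(Y_\zeta))\ge t/2$, whence $\rho(Y_\zeta)\asymp L$. By \eqref{link},
$|\rho(Y_\zeta)-R_{t_1}|\le C(1+|\Delta|/\sigma)$. Then \eqref{stage} gives
$U(t_1,Y_\zeta)\ge c\sigma^{-1}e^{-C\Delta^2/\sigma^2}$, and \eqref{FK} gives
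\eqref{LA}. Theorem \ref{thm2} is proved.\qed

\section{Proof of the Tail Asymptotics}\label{s6}

\subsection{Set-up}
In case (i) of Theorem \ref{thm3}, the initial datum is not a Dirac mass. By
Fournier and Heydecker \cite{FH}, $f$ is then smooth for $t>0$, and all its
weighted Sobolev norms are bounded on $[t_0,\infty)$ for every $t_0>0$. Shifting
the origin of time, we may assume (A). We set $g=f$ in that case.

Let $k=2$ if $\gamma>0$, and $k=2-\gamma$ if $\gamma<0$. By Theorem \ref{thm1} and
\eqref{rep}, $g(s,\cdot)$ lies between two multiples of functions of the form
$e^{-\beta|v|^k}$, with $\beta>0$, locally uniformly in $s>0$. For $\gamma<0$, the
upper bound holds with $\beta=c/s$.

Let $\mathcal D=\bar a:\nabla^2$ and $n=\gamma+2k-2$. Thus $n>k$ if $\gamma>0$, and
$n=k$ if $\gamma<0$. By Lemma \ref{coef}, as $|v|\to\infty$,
\begin{equation}\label{ham}
e^{\beta|v|^k}\mathcal De^{-\beta|v|^k}
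=|v|^n\bigl(H(\beta,\lambda(s,\hat v))+o(1)\bigr),\qquad
H(\beta,\lambda)=
\begin{cases}4\beta(\beta\lambda-1),&\gamma>0,\\ k^2\beta^2\lambda,&\gamma<0,\end{cases}
\end{equation}
uniformly in $s$ and locally uniformly in $\beta$. Also $\bar c=o(|v|^n)$. In the
next two lemmas, $0<s_0<s_1$ and $\beta$ is a positive $C^1$ function on
$[s_0,s_1]$.

\subsection{Two barriers}

\begin{lemma}\label{sup}
Assume that $g(s_0,v)\le Ce^{-\beta(s_0)|v|^k}$. Assume that, on $[s_0,s_1]$,
\[
\beta\Lambda<1\ \text{ if }\gamma>0,\qquad(1/\beta)'>k^2\Lambda\ \text{ if }\gamma<0 .
\]
Then $g(s_1,v)\le C'e^{-\beta(s_1)|v|^k}$ for some $C'$.
\end{lemma}

\begin{proof}
By \eqref{ham}, $e^{-\beta(s)|v|^k}$ is a supersolution of \eqref{lin} for
$|v|\ge K$, with $K$ large. So is $|v|^{-5}$, because
$(\mathcal D+\bar c)|v|^{-5}=(2\gamma-4+o(1))|v|^{\gamma-5}$. For $C'$ large and any
$\varepsilon>0$, the function $C'e^{-\beta(s)|v|^k}+\varepsilon|v|^{-5}$ dominates
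$g$ at time $s_0$, on $\{|v|=K\}$ and near infinity. We apply the comparison
principle on large annuli and let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{sub}
Assume that $g(s_0,v)\ge ce^{-\beta(s_0)|v|^k}$. Assume that, for some fixed unit
vector $e$, on $[s_0,s_1]$,
\[
\beta\lambda(\cdot,e)>1\ \text{ if }\gamma>0,\qquad
(1/\beta)'<k^2\lambda(\cdot,e)\ \text{ if }\gamma<0 .
\]
Then $\liminf_{|v|\to\infty}|v|^{-k}\log g(s_1,v)\ge-\beta(s_1)$.
\end{lemma}

\begin{proof}
The constants may here depend on $\beta$.

\textit{Radial cost.} Let $\chi=\hat v\cdot e-\cos\alpha$, with $\alpha>0$ so small
that the strict inequality of the statement holds for all directions in the cone
$\{\chi\ge0\}$. Set $V=\chi^2e^{-\beta(s)|v|^k}$ in this cone. By \eqref{ham}, for
$|v|$ large,
\[
e^{\beta|v|^k}(\mathcal D-\partial_s)V\ge c|v|^n\chi^2
+2\nabla\chi\cdot\bar a\nabla\chi+2\chi\mathcal D\chi
-4k\beta|v|^{k-2}\chi\,\bar av\cdot\nabla\chi .
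\]
Let $S=|\hat v\times e|$. By \eqref{ell},
$\nabla\chi\cdot\bar a\nabla\chi\ge c|v|^\gamma S^2$ and
$|\mathcal D\chi|\le C|v|^\gamma$. As $a(v)v=0$, \eqref{exp1} gives
$|\bar av\cdot\nabla\chi|\le C|v|^\gamma$. The right-hand side is thus at least
\[
|v|^\gamma\bigl(c|v|^{2k-2}\chi^2+cS^2-C|v|^{k-2}\chi\bigr)
\ge|v|^\gamma\chi\bigl(c|v|^{k-1}(\chi+S)-C|v|^{k-2}\bigr).
\]
Since $\chi+S\ge c$ in the cone, this is nonnegative for $|v|\ge K$, with $K$ large.
On the other hand, $(\partial_s-\mathcal D)g=\bar cg\ge0$. The function $V$ vanishes
on the boundary of the cone and at infinity, and $g$ is positive. The maximum
principle gives $g\ge cV$, and so
\begin{equation}\label{ray}
g(s,ye)\ge c\,e^{-\beta(s)y^k},\qquad s\in[s_0,s_1],\ \ y\ge K .
\end{equation}

\textit{Tangential cost.} Let $\varepsilon>0$ be small and $|v|$ be large. Take
$T=\varepsilon r^{-\gamma}$ if $\gamma>0$, and $T=\varepsilon$ if $\gamma<0$. Set
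$w=|\phi_{-T}v|\,e$. By (F), $|w|\le(1+C\varepsilon)|v|$. Moreover
$\dd(v,\phi_Tw)\le2$. So \eqref{H2} gives
\[
\log g(s_1,v)\ge\log g(s_1-T,w)-\frac{C}{Tr^\gamma}-C .
\]
The last two terms are $o(|v|^k)$. We use \eqref{ray}, let $|v|\to\infty$, and then
let $\varepsilon\to0$.
\end{proof}

\subsection{Conclusion}
The function $\lambda$ is continuous, by (A). Fix $t>0$.

Let $\gamma>0$. If $\beta_*<1/\Lambda(t)$, then $\beta_*\Lambda<1$ on some interval
$[t-\eta,t]$. We apply Lemma \ref{sup} on it, with $\beta$ affine and increasing
from a small value to $\beta_*$. If $\beta_*>1/\Lambda(t)$, we choose $e$ with
$\lambda(t,e)=\Lambda(t)$. Then $\beta_*\lambda(\cdot,e)>1$ on some interval
$[t-\eta,t]$. We apply Lemma \ref{sub}, with $\beta$ affine and decreasing from a
large value to $\beta_*$. This proves (i).

Let $\gamma<0$ and let $\eta>0$ be small. Lemma \ref{sup} applies on $[\eta,t]$
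with
\[
\frac1{\beta(s)}=C\eta+\eta s+k^2\int_\eta^s\Lambda(s')\,ds' .
\]
Letting $\eta\to0$ gives the upper bound in (ii). For the lower bound, cut
$[\eta,t]$ into intervals on each of which $\lambda(\cdot,e)>\Lambda-\eta$ for some
fixed $e$. Start at time $\eta$ from any admissible $\beta$. Apply Lemma \ref{sub}
on the successive intervals, with $(1/\beta)'=k^2(\Lambda-\eta)$, increasing
$\beta$ by an arbitrarily small amount at each junction. We obtain
\[
\liminf_{|v|\to\infty}\frac{\log g(t,v)}{|v|^k}
\ge-\Bigl(k^2\int_\eta^t(\Lambda(s)-\eta)\,ds\Bigr)^{-1}.
\]
Letting $\eta\to0$ completes the proof of Theorem \ref{thm3}.\qed

\end{document}
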